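\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\newtheoremstyle{slanted}{1em}{1em}{\itshape}{}{\bfseries}{. ---}{0.5em}{}
\theoremstyle{slanted}
\newtheorem{IntroTheorem}{Theorem}
\renewcommand{\theIntroTheorem}{\Alph{IntroTheorem}}
\swapnumbers
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{Proposition}[subsection]{Proposition}
\setlist[enumerate,1]{label={\upshape(\roman*)}}
\newcommand{\para}[1]{\subsection{#1}\textbf{---}\;}
\newcommand{\parref}[1]{{\bf\ref{#1}}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\wt}{wt}
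\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\pr}{pr}

\title{Separable unirationality of \(q\)-bics and complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Over an algebraically closed field of any characteristic, every smooth complete
intersection whose dimension is large compared to its degrees is separably
unirational. In characteristic zero, the case of hypersurfaces is a theorem of
Harris, Mazur, and Pandharipande. The classical constructions become inseparable
on \(q\)-bic hypersurfaces, and are replaced here by families of curves along
which the equations are linear. For smooth \(q\)-bics the bound is explicit:
those of degree \(d\) in \(\PP^n\) are separably unirational once \(n \geq 2d\).
\end{abstract}
\maketitle

\section*{Introduction}
A variety \(X\) over an algebraically closed field \(\kk\) is \emph{separably
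unirational} if it receives a dominant, generically smooth rational map from a
projective space. In characteristic \(p > 0\), it is this property, rather than
unirationality, that has the expected geometric consequences. For instance, it
produces very free rational curves and excludes pluricanonical forms. By
contrast, for \(q\) a power of \(p\), the Fermat surface of degree \(q+1\) is
unirational \cite{Shioda}, although it is of general type when \(q \geq 4\).

Harris, Mazur, and Pandharipande \cite{HMP} proved that, in characteristic zero,
\emph{every} smooth hypersurface of degree \(d\) and sufficiently large dimension
is unirational. The main result of this article is that the same holds, with
separability, in all characteristics:

\begin{IntroTheorem}\label{main}
For all positive integers \(d_1,\ldots,d_r\), there is an integer \(N\) such
that, over any algebraically closed field, every smooth complete intersection of
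multidegree \((d_1,\ldots,d_r)\) in \(\PP^n\) with \(n \geq N\) is separably
unirational.
\end{IntroTheorem}

See \parref{proof-main}. The bound does not depend on the field, but the proof
does not compute it.

The difficulty is already visible on \emph{\(q\)-bic hypersurfaces}, the loci of
isotropic vectors of the \(q\)-bic forms studied by Cheng in \cite{Cheng:Forms}.
The classical argument projects from a linear subspace of \(X\), and then makes a
base change to find a linear space in the intersection of the generic fibre with
the centre. For the smooth \(q\)-bic \(\sum_i (x_i^q y_i + x_i y_i^q) = 0\),
projected from \(x = 0\), that intersection is \(\sum_i x_i y_i^q = 0\). It has no
point over any separable extension of the function field of the base, however
large the dimension. Nevertheless:

\begin{IntroTheorem}\label{qbic}
Every smooth \(q\)-bic hypersurface in \(\PP^n\) with \(n \geq 2q+2\) is separably
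unirational.
\end{IntroTheorem}

See \parref{proof-qbic}. This bound is linear in the degree \(q+1\), and it is
optimal up to a factor of \(2\), since the canonical bundle has sections when
\(n \leq q\).

The construction behind both results is as follows. Let \(F\) be a form on a
vector space \(V\). Suppose given a rational variety \(T\) and a family of
polynomial curves \(f \colon T \times \Aff^1 \to V\) such that
\[
F(f(t)) = F(f(0)) + t,
\]
and such that \(f(0) \colon T \to V\) is smooth at some point lying over
\(F = 0\). Evaluating at \(t = -F(f(0))\) then parameterizes \(F = 0\) separably.
The displayed condition is a system of equations of degree less than \(\deg F\)
in the point \(f(0)\), which suggests an induction. That induction must handle
several forms at once, and it proves a statement about forms of high
\emph{strength}, a notion recalled in \parref{strength}.

Call a tuple \(F = (F_1,\ldots,F_r)\) of forms on \(V\) \emph{parameterizable} if
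there are an open subset \(\Omega \subseteq \Aff^r \times \Aff^m\) meeting
\(\{0\} \times \Aff^m\), and a smooth morphism \(\Psi \colon \Omega \to V\), such
that \(F \circ \Psi = \pr_1\).

\begin{IntroTheorem}\label{strong}
For all positive integers \(d_1,\ldots,d_r\), there is an integer \(N\) such
that, over any algebraically closed field, every tuple of forms of these degrees
with collective strength at least \(N\) is parameterizable.
\end{IntroTheorem}

See \parref{systems-parameterizable} and \parref{proof-main}. Two phenomena
specific to characteristic \(p\) shape the proof. First, some of the equations on
\(f\) are \(q\)-th powers as functions of \(f(0)\). These are replaced by
equations admitting \(q\)-th roots, using a normal form
\(F = \sum_k x_k H_k^q\) that generalizes the shape of a \(q\)-bic: see
\parref{purify}. Second, the resulting equations have to be solved rationally.
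This is done by isolating Taylor coefficients of \(F\) that are independent of
all the preceding ones: see \parref{independence}.

\subsection*{Earlier work}\textbf{---}\;
Unirationality of general complete intersections of low degree goes back to
Morin and Predonzan; see \cite{PS}. The bound of \cite{HMP} has been improved in
characteristic zero, notably in \cite{BR, Cheng:Tangent}. The latter uses
residual points of highly tangent lines, of which the curves above are a higher
degree version. In characteristic \(p\), Cheng \cite{Cheng:Profiles} proves that a
general complete intersection of large dimension relative to its \emph{profile}
is unirational. That result includes varieties of general type, so its
parameterizations cannot in general be separable.

Theorem \ref{main} implies that smooth complete intersections of large dimension
are separably rationally connected in every characteristic. This property was
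established for general Fano complete intersections in \cite{Zhu, CZ}, and for
smooth ones in large characteristic in \cite{STZ}. See \cite{BMR, LT} for the
question of arbitrary smooth hypersurfaces, \cite{Cheng:Free} for the difficulty
caused by \(q\)-bics, and \cite{WW} for a smooth Fano variety without free
rational curves.

The one deep external input is the theorem of Ananyan and Hochster \cite{AH},
used in the ultraproduct form introduced by Erman, Sam, and Snowden \cite{ESS}.
The idea of combining it with Brauer's orthogonalization method, on which
\parref{blocks-exist} is a variation, is due to Bik, Draisma, and Snowden
\cite{BDS}.

\subsection*{Outline}\textbf{---}\;
The \(q\)-bic case is a self-contained computation, and is given in
\S\parref{section-qbics}. Limits of polynomial rings are set up in
\S\parref{section-limits}. The normal form for equations is obtained in
\S\parref{section-pure}, and the independence of Taylor coefficients in
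\S\parref{section-taylor}. The curves are constructed in
\S\parref{section-curves}, and the induction is carried out in
\S\parref{section-parameterization}.

\section{\texorpdfstring{\(q\)}{q}-bics}\label{section-qbics}
In this Section, \(\kk\) is algebraically closed of characteristic \(p > 0\) and
\(q > 1\) is a power of \(p\). A \(q\)-bic hypersurface has an equation
\(\sum_{i,j} B_{ij} x_i^q x_j\), and it is smooth exactly when the Gram matrix
\(B\) is invertible. All nonsingular \(q\)-bic forms of a given dimension are
isomorphic by \cite[Theorem A]{Cheng:Forms}, so any invertible \(B\) may be used.

\para{The curves}\label{qbic-curves}
Assume \(\dim V \geq 2q+3\) and consider
\[
F = \sum\nolimits_{k = 1}^{q+1} (a_k^q b_k + b_k^q a_{k+1}) + a_{q+2}^q a_1
+ \sum\nolimits_j w_j^{q+1},
\]
whose Gram matrix is a permutation matrix. Let \(V^\circ\) be the open subset
\(a_{q+1} \neq 0\). Given \(v = (a,b,w) \in V^\circ\) and
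\(u = (u_1,\ldots,u_q) \in \Aff^q\), define polynomials
\(x = \sum_{k=1}^q x_k t^k\) and \(y = \sum_{k=1}^q y_k t^k\) by
\begin{align*}
x & = -\sum\nolimits_{k = 2}^q u_k^q t^k, \\
a_{q+1}^q\, y & = t + u_1 t^q - a_{q+2}^q t - a_q^q\, x
- \sum\nolimits_{k = 2}^q \big(b_{k-1}^q t^k + a_{k-1}^q u_k t^q\big).
\end{align*}
Let \(f(t)\) be obtained from \(v\) by the substitutions
\[
a_k \mapsto a_k + t^k \;\; (1 \leq k \leq q), \quad
b_{k-1} \mapsto b_{k-1} + u_k t^q \;\; (2 \leq k \leq q), \quad
b_q \mapsto b_q + x, \quad
b_{q+1} \mapsto b_{q+1} + y,
\]
with all other coordinates unchanged. Expanding gives
\begin{multline*}
F(f(t)) - F(v) =
\sum\nolimits_{k=1}^q b_k t^{qk} + (a_q^q + t^{q^2}) x + a_{q+1}^q y
+ a_{q+1} x^q + a_{q+2} y^q + a_{q+2}^q t \\
+ \sum\nolimits_{k=2}^q \big(a_{k-1}^q u_k t^q + u_k t^{qk} + b_{k-1}^q t^k
+ a_k u_k^q t^{q^2} + u_k^q t^{q^2+k}\big).
\end{multline*}
By the choice of \(x\) and \(y\), this equals \(t + \sum_{k=1}^q E_k t^{qk}\),
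where
\[
E_k = b_k + u_k + a_{q+1} x_k^q + a_{q+2} y_k^q
+ \delta_{k,q} \sum\nolimits_{l = 2}^q a_l u_l^q.
\]

\para{Proof of Theorem \ref{qbic}}\label{proof-qbic}
Let \(T \subset V^\circ \times \Aff^q\) be defined by \(E_1 = \cdots = E_q = 0\).
Among \(b_1,\ldots,b_q\), the coefficient \(y_k\) involves at most \(b_{k-1}\). The
equations may therefore be solved successively for \(b_1,\ldots,b_q\), and \(T\)
is isomorphic to an open subset of an affine space. Apart from the term \(u_k\),
the variables \(u\) enter \(E_k\) only through \(q\)-th powers. Thus
\(\partial E/\partial u\) is the identity matrix, and \(T \to V\) is \'etale.

Let \(\widehat X \subset V\) be the cone \(F = 0\). Since \(F(f(t)) = F(v) + t\)
on \(T\), there is a morphism
\[
\psi \colon T \to \widehat X, \qquad (v,u) \mapsto f(-F(v)).
\]
On \(T \times_V \widehat X\), it restricts to the \'etale projection to
\(\widehat X\). This subscheme contains the point at which \(a_{q+1} = 1\) and all
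other coordinates of \((v,u)\) vanish, and \(\widehat X\) is smooth at its image.
So the differential of \(\psi\) is surjective there. Composing with
\(\widehat X \setminus \{0\} \to X\) gives the result. \qed

\section{Limits}\label{section-limits}
This Section recalls the setting in which forms of high strength become
independent variables, and introduces a measure of how many variables are needed
to express a given set of forms.

\para{Strength}\label{strength}
The \emph{strength} of a form of positive degree is the least \(\sigma\) for which
it can be written as \(\sum_{s=1}^\sigma A_s B_s\) with \(A_s\) and \(B_s\) forms
of positive degree. A nonzero linear form has infinite strength. The
\emph{collective strength} of a tuple is the least strength of a nontrivial
linear combination of entries of equal degree. The following is
\cite[Corollary A]{AH} with \(\eta = 1\):

\begin{Theorem}[Ananyan--Hochster]\label{AH}
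Given \(r\) and \(d\), there is an \(N\) such that, over any algebraically closed
field, any \(r\) forms of degree at most \(d\) and collective strength at least
\(N\) are a regular sequence, and their zero scheme is integral and normal. \qed
\end{Theorem}

\para{Limit spaces}\label{limit-spaces}
Fix a nonprincipal ultrafilter on the natural numbers, whose elements will be
denoted \(\lambda\). A statement holds \emph{for almost all \(\lambda\)} if it
holds on a set in the ultrafilter. Fix algebraically closed fields
\(\kk_\lambda\). Their ultraproduct \(K\) is algebraically closed; let
\(p \geq 0\) be its characteristic. A \emph{limit space} is an ultraproduct \(V\)
of finite-dimensional \(\kk_\lambda\)-vector spaces \(V_\lambda\). Its ring of
polynomials is the graded \(K\)-algebra \(R = R(V)\) in which \(R_d\) is the
ultraproduct of the \(\Sym^d V_\lambda^\vee\). Elements of \(R\) are determined by
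the functions they define on \(V\). Subspaces of, and linear maps between, limit
spaces are always taken to be ultraproducts of such. This includes all
finite-dimensional subspaces, and all linear maps from a finite-dimensional
space.

Two standard facts will be used. By \L o\'s's theorem, a first-order statement
about finitely many vectors and forms holds in the limit if and only if it holds
for almost all \(\lambda\). By countable saturation, countably many such
conditions on a tuple of vectors can be satisfied simultaneously if any finitely
many can.

\para{Systems}\label{systems}
Elements of \(R_+^2\) are called \emph{decomposable}. A \emph{system} is a finite
tuple \(h = (h_1,\ldots,h_s)\) of forms in \(R_+\) that are linearly independent
modulo \(R_+^2\). Equivalently, for each \(N\), the tuple \(h_\lambda\) has
collective strength at least \(N\) for almost all \(\lambda\). So \parref{AH}
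applies to \(h_\lambda\) for almost all \(\lambda\). A regular sequence of forms
is algebraically independent and defines a surjective map to affine space. Hence
the \(h_i\) are algebraically independent, and \(h \colon V \to K^s\) is
surjective.

It follows, as in \cite{ESS}, that \(R\) is a polynomial ring on any homogeneous
lift of a basis of \(R_+/R_+^2\). In particular, if \(B \subseteq R\) is generated
by a system, then \(R\) is a polynomial ring over \(B\), and there is a graded
retraction \(R \to B\). Moreover, any system contained in \(B\) extends to a
system generating \(B\). In \(R(V^m)\), which is graded by the degrees in each of
the \(m\) vector arguments, the variables may be chosen multihomogeneous.

\para{Shapes}\label{shapes}
The \emph{shape} of a finite tuple of forms in \(R_+\) is the sequence
\((s_1,s_2,\ldots)\), where \(s_j\) counts the entries of degree \(j\). Compare two
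shapes at the largest \(j\) at which they differ. This well-orders the countable
set of shapes. For a finite set \(\cT\) of forms, let \(\sh(\cT)\) be the least
shape of a tuple \(h\) with \(\cT \subset K[h]\), and call any \(h\) attaining it a
\emph{minimal tuple} for \(\cT\).

\begin{Lemma}\label{shape-lemma}
Let \(h\) be a minimal tuple for \(\cT\). Then:
\begin{enumerate}
\item \(h\) is a system;
\item if \(B \supset \cT\) is generated by a system, then \(B\) contains a minimal
tuple for \(\cT\); and
\item for a linear map \(\sigma \colon U \to V\) of limit spaces,
\(\sh(\sigma^*\cT) \leq \sh(\cT)\). Equality holds if \(\sigma^* h\) is a system,
and fails if \(\sigma^*\) annihilates an entry of \(h\).
\end{enumerate}
\end{Lemma}

\begin{proof}
If a nontrivial combination of entries of one degree were decomposable, one entry
could be traded for forms of smaller degree, lowering the shape. This gives (i).
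For (ii), apply a retraction \(R \to B\) to \(h\). The inequality in (iii) and the
last assertion follow by pulling back \(h\). If \(\sigma^*h\) is a system, then
\(\sigma^* \colon K[h] \to K[\sigma^* h]\) is an isomorphism, and by (ii) its
target contains a minimal tuple for \(\sigma^*\cT\). Transporting this tuple back
gives equality.
\end{proof}

\section{Pure systems}\label{section-pure}
The aim of this Section is to replace a system by one in which each equation
displays how inseparable its derivatives are. Such equations can then be
restricted to prescribed monomials. From now on \(q\) denotes a power of \(p\),
possibly \(q = 1\). If \(p = 0\), then always \(q = 1\).

\para{The Frobenius filtration}\label{filtration}
Say that \(F \in R_d\) has \emph{level \(q\)} if, for almost all \(\lambda\), all
partial derivatives of \(F_\lambda\) are \(q\)-th powers:
\(\partial_k F = H_k^q\). For \(d \geq 2\), let \(\bar R_d^{(q)}\) be the image in
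\(R_d/(R_+^2)_d\) of the vector space of forms of level \(q\). This is a
decreasing filtration. A form with vanishing derivatives is zero or a \(p\)-th
power, so \(\bar R_d^{(q)} = 0\) unless \(q\) divides \(d-1\). When \(p = 0\), put
\(\bar R_d^{(pq)} = 0\).

Suppose \(d - 1 = qb\) with \(b \geq 1\). For any \(F \in R_d\), let
\(\Phi_q(F) \in R(V^3)\) be the coefficient of \(x y^q z^{q(b-1)}\) in
\(F(xu_1 + yu_2 + zu_3)\). If \(F\) has level \(q\), then
\[
\Phi_q(F) = \sum\nolimits_k u_{1,k} \big(\partial_{u_2} H_k(u_3)\big)^q.
\]
If in addition \(p\) divides \(d - 1\), as it does when \(q > 1\), then Euler's
identity reads \(F = \sum_k x_k H_k^q\) in coordinates \(x_k\) on \(V_\lambda\).

\begin{Lemma}\label{raise-level}
Let \(F \in R_d\) have level \(q\), where \(d - 1 = qb \geq 1\). If \(\Phi_q(F)\) is
decomposable, then the class of \(F\) lies in \(\bar R_d^{(pq)}\).
\end{Lemma}

\begin{proof}
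Write \(\Phi_q(F) = \sum_s A_s B_s\) with multihomogeneous factors of positive
degree. Since \(\Phi_q(F)\) is linear in \(u_1\), the \(B_s\) may be assumed not to
involve \(u_1\). They are polynomials in a bihomogeneous system \((g,g')\) of
forms of degree less than \(d\). Here \(g\) involves only \(u_3\), and \(g'\)
consists of \(\rho\) forms of positive degree in \(u_2\).

Now work at almost all \(\lambda\), and let \(Y \subseteq V_\lambda\) be the
variety \(g = 0\). For \(u_3 \in Y\), the locus \(g'(-,u_3) = 0\) contains the
origin, so it has codimension at most \(\rho\). It lies in the common kernel of
the differentials \(dH_k\) at \(u_3\). Thus there are \(\rho\) of the \(H_k\) whose
differentials span all the \(dH_k\) at the generic point of \(Y\). As \(\lambda\)
varies, these define \(\rho\) elements of \(R_b\). Extend \(g\) to a system
\(g''\), of forms of degree less than \(d\), such that \(K[g'']\) contains these
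elements. Let \(Y'' \subseteq Y\) be the normal variety \(g'' = 0\).

The rank of the differentials \((dg'', dH)\) is at most the length of \(g''\) at
the generic point of \(Y\), hence everywhere on \(Y\). At a smooth point of
\(Y''\), the \(dg''\) are independent, so they span every \(dH_k\). Therefore each
\(H_k\) restricts to a function on \(Y''\) with zero differential.

A form on the normal cone \(Y''\) with zero differential vanishes if its degree is
invertible in \(\kk_\lambda\), by Euler's identity. Otherwise it is a \(p\)-th
power in the function field, and so in the coordinate ring. If \(p > 0\) divides
\(d-1\), it follows that \(H_k \equiv (H_k')^p\) modulo \((g'')\) for some forms
\(H_k'\), possibly zero. Then \(F \equiv \sum_k x_k (H_k')^{pq}\) modulo \((g'')\),
and the right side has level \(pq\). In the remaining case, \(q = 1\) and the
\(H_k = \partial_k F\) vanish on \(Y''\). Then \(F\) has zero differential on
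\(Y''\), so it is zero or a \(p\)-th power modulo \((g'')\). In both cases the
claim follows, because elements of degree \(d\) in the ideal \((g'')\) are
decomposable.
\end{proof}

\para{Definition}\label{pure}
A \emph{pure system} is a system \((F_1,\ldots,F_r)\) of degrees
\(d_1 \leq \cdots \leq d_r\), together with factorizations \(d_i - 1 = q_i b_i\),
such that \(q_i = 1\) if \(d_i = 1\), and such that whenever \(d_i \geq 2\):
\begin{enumerate}
\item \(F_i\) has level \(q_i\);
\item \(q_j \geq q_i\) for all \(j < i\) with \(d_j = d_i\); and
\item modulo decomposables, \(\Phi_{q_i}(F_i)\) is not a linear combination of the
\(\Phi_{q_i}(F_j)\) with \(j < i\) and \(d_j = d_i\).
\end{enumerate}

\begin{Proposition}\label{purify}
Every system lies in the algebra generated by a pure system that has the same
top degree and the same number of entries of top degree.
\end{Proposition}

\begin{proof}
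Treat the degrees \(d\) in descending order, starting with the given forms. For
\(d \geq 2\), let \(L \subseteq R_d/(R_+^2)_d\) be the span of the forms of degree
\(d\) at hand. Choose a basis of \(L\) adapted to the filtration
\(L \cap \bar R_d^{(q)}\), listed by decreasing \(q\). Represent each basis element
by a form \(F_i\) of the largest possible level \(q_i\). The old forms of degree
\(d\) are combinations of the \(F_i\) up to finitely many products. Add the factors
of these products to the forms at hand, and continue. In degree \(1\), choose any
basis.

Only \parref{pure}(iii) needs to be checked. If it failed, then by
\parref{raise-level} some \(F_i - \sum_{j<i} c_j F_j\) would have its class in
\(L \cap \bar R_d^{(pq_i)}\). This space is spanned by earlier basis elements,
which is a contradiction.
\end{proof}

\para{Blocks}\label{blocks}
Fix a pure system \(F\). Let \(\cA\) be a finite set in which each \(\alpha\) has a
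\emph{label} \(i(\alpha) \in \{1,\ldots,r\}\). Write
\(x_\alpha, y_\alpha, z_\alpha\) for the coordinates on \(K^{3\cA}\). For
\(i = i(\alpha)\), set
\[
m_\alpha = x_\alpha\, y_\alpha^{q_i}\, z_\alpha^{q_i(b_i - 1)}
\;\;\text{if } d_i \geq 2,
\qquad
m_\alpha = x_\alpha \;\;\text{if } d_i = 1.
\]
A linear map \(\kappa \colon K^{3\cA} \to V\) is a \emph{family of blocks over} a
subspace \(U \subseteq V\) if, for all \(j\) and all \(u \in U\),
\[
F_j(u + \kappa(x,y,z)) = F_j(u) + \sum\nolimits_{i(\alpha) = j} m_\alpha
+ P_j\big(u, (m_\alpha)_{i(\alpha) < j}\big).
\]
Here \(P_j\) is a polynomial in the indicated \(m_\alpha\), without constant term,
whose coefficients lie in \(R(U)\).

\begin{Lemma}\label{blocks-exist}
Families of blocks exist over every finite-dimensional subspace \(U\).
\end{Lemma}

\begin{proof}
View \(\kappa\) as a point of \(V^{3\cA}\), and expand
\(F_j(u + \kappa(x,y,z)) - F_j(u)\) in the coordinates of \(u\) and in \(x,y,z\).
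This gives finitely many coefficients, each a multihomogeneous element of
\(R(V^{3\cA})\). The multidegree of a coefficient is the exponent of the
corresponding monomial in \(x,y,z\).

Let \(\Phi_\alpha\) be the coefficient of \(m_\alpha\) in the expansion of
\(F_{i(\alpha)}\). By \parref{pure}(iii), or by linear independence in degree
\(1\), multihomogeneous variables for \(R(V^{3\cA})\) may be chosen with two
properties. They include the \(\Phi_\alpha\); and for \(j < i(\alpha)\) with
\(d_j = d_{i(\alpha)}\), the coefficient of \(m_\alpha\) in the expansion of
\(F_j\) is a combination of the other variables modulo decomposables.

The coefficients involve only finitely many variables. By \parref{systems}, there
is a point \(\kappa\) at which every \(\Phi_\alpha\) equals \(1\) and the rest of
these variables vanish. At \(\kappa\), a coefficient can be nonzero only if its
multidegree is a sum of multidegrees of the \(\Phi_\alpha\). So only monomials in
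the \(m_\alpha\) occur. If \(i(\alpha) \geq j\), then for degree reasons
\(m_\alpha\) occurs in \(F_j\) only when \(d_j = d_{i(\alpha)}\), and only with a
constant coefficient. By the choice of variables, that constant is \(1\) for
\(j = i(\alpha)\), and \(0\) for \(j < i(\alpha)\).
\end{proof}

The subspace \(U\) may also be taken large enough to preserve given systems:

\begin{Lemma}\label{blocks-large}
Given a finite-dimensional \(U_0 \subseteq V\), finitely many systems in \(R\), and
a labelled set \(\cA\), there is a subspace \(U \supseteq U_0\) on which each of the
given systems restricts to a system, together with a family of blocks for \(F\)
over \(U\).
\end{Lemma}

\begin{proof}
A system contained in \(K[F']\) restricts to a system whenever \(F'\) does. So by
\parref{purify}, the given systems may be assumed pure. Let \(F'\) be one of them,
and take a family of blocks for \(F'\) over \(\{0\}\) with \(2N\) blocks of each
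label. Consider a nontrivial combination of entries of \(F'\) of equal degree, and
let \(F_i'\) be the last entry that occurs. On the blocks of label \(i\), the
combination restricts to a nonzero multiple of \(\sum m_\alpha\). In degree at
least \(2\), the partial derivatives of this form vanish only in codimension at
least \(2N\). Those of a form of strength \(\sigma\) vanish in codimension at most
\(2\sigma\). Hence \(F'\) has collective strength at least \(N\) on the span of the
blocks, and on any larger subspace.

Adding up such spans and applying \parref{blocks-exist} shows the following, for
each \(N\) and almost all \(\lambda\). There is a subspace
\(U_\lambda \supseteq U_{0,\lambda}\) on which all the given systems have
collective strength at least \(N\), together with a family of blocks for
\(F_\lambda\) over \(U_\lambda\). For each \(\lambda\), make such a choice with the
largest possible \(N \leq \lambda\), and take the ultraproduct.
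\end{proof}

\section{Taylor coefficients}\label{section-taylor}
Fix a pure system \(F\) with \(d_r \geq 2\). This Section shows that, along a
suitable linear map, certain Taylor coefficients of \(F\) are new variables.

\para{Marked coefficients}\label{marked}
Let \(W\) be a finite-dimensional \(K\)-vector space with coordinates, each of
which has a \emph{weight} in \(\mathbf{Z}_{\geq 0}\). For a linear map
\(\iota \colon W \to V\), write
\[
F_i(v + \iota w) = \sum\nolimits_\beta \Theta_{i,\beta}(v)\, w^\beta,
\qquad \Theta_{i,\beta} \in R_{d_i - |\beta|}.
\]
Let \(\cC\) be the set of pairs \((i,\beta)\) with \(|\beta| < d_i\), with the pair
\((r,0)\) omitted. The \emph{key} of \((i,\beta)\) is \((\wt w^\beta, i)\), and keys
are ordered lexicographically. Suppose given a subset \(\cS \subseteq \cC\) of
\emph{marked} indices \(\epsilon = (i,\beta)\), each of one of two kinds. Writing
\((q,b) = (q_i,b_i)\), these are:
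\begin{enumerate}[label={\upshape(\Roman*)}]
\item \(w^\beta = (w_1 w_2^{b-1})^q\) for coordinates \(w_1, w_2\), or else
\(d_i = 1\) and \(w^\beta = 1\);
\item \(q > 1\) and \(w^\beta = w_1 w_2^{q(b-1)}\) for distinct coordinates
\(w_1, w_2\).
\end{enumerate}
For kind (I), \(\Theta_\epsilon\) is a linear form \(\ell_\epsilon\). For kind (II),
\(\Theta_\epsilon\) is the coefficient of \(w_2^{q(b-1)}\) in
\(\partial F_i(v + \iota w)/\partial w_1\), which is a \(q\)-th power. So
\(\Theta_\epsilon = \ell_\epsilon^q\) for a linear form \(\ell_\epsilon\).

\begin{Proposition}\label{independence}
Given \(\iota_0 \colon W \to V\), there is a linear map \(\iota\) with
\(F_i \circ \iota = F_i \circ \iota_0\) for all \(i\), and a tuple of forms \(h\),
such that:
\begin{enumerate}
\item \((h,\ell)\) is a system, where \(\ell = (\ell_\epsilon)_{\epsilon \in \cS}\);
\item for unmarked \(c \in \cC\), the form \(\Theta_c\) is a polynomial in \(h\) and
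in those \(\ell_\epsilon\) whose key is strictly smaller than that of \(c\); and
\item \((h,\ell)\) has no entries of degree greater than \(d_r\), and has fewer
entries of degree \(d_r\) than \(F\).
\end{enumerate}
\end{Proposition}

\begin{proof}
Totally order \(\cC\) by keys, putting marked indices last among those of equal
key. Put \(\Theta'_c = \ell_c\) for marked \(c\), and \(\Theta'_c = \Theta_c\)
otherwise. For \(\epsilon \in \cS\), let
\(\cT_\epsilon(\iota) = \{\Theta'_c : c < \epsilon\}\). Call \(\iota\)
\emph{admissible} if \(F_i \circ \iota = F_i \circ \iota_0\) for all \(i\).

\smallskip
\textbf{Step 1.} \emph{There is an admissible \(\iota\) for which the tuple
\((\sh \cT_\epsilon(\iota))_{\epsilon \in \cS}\) is maximal in the product order.}

For a given shape, the assertion that \(\cT_\epsilon(\iota)\) is not contained in
the algebra generated by a tuple of that shape is a first-order condition on
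\(\iota\). A lower bound for \(\sh \cT_\epsilon(\iota)\) is thus a countable
conjunction of such conditions. There are only countably many tuples of shapes.
So by countable saturation, every chain of tuples realized by admissible maps has
an upper bound realized by an admissible map. Now apply Zorn's lemma.

\smallskip
\textbf{Step 2.} \emph{There is an admissible \(\iota'\) such that, for each
\(\epsilon \in \cS\), the form \(\ell_\epsilon(\iota')\) does not lie in the algebra
generated by any minimal tuple for \(\cT_\epsilon(\iota')\).}

Take \(\iota\) as in Step 1, and label \(\epsilon = (i,\beta) \in \cS\) by \(i\).
Apply \parref{blocks-large} to \(U_0 = \iota(W)\), to a minimal tuple for each
\(\cT_\epsilon(\iota)\), and to \(\cA = \cS\). This gives a subspace \(U\) and a
family of blocks \(\kappa\) over \(U\). By \parref{shape-lemma}(iii),
\[
\sh\big(\cT_\epsilon(\iota)|_U\big) = \sh \cT_\epsilon(\iota)
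\quad\text{for all } \epsilon \in \cS.
\]
Define \(\pi \colon W \to K^{3\cS}\) by setting
\((x_\epsilon,y_\epsilon,z_\epsilon)\) equal to \((0,w_1,w_2)\) for kind (I) and to
\((w_1,0,w_2)\) for kind (II); when \(d_i = 1\), set it to \((0,0,0)\). Let
\(\eta_\epsilon \in V\) be the image under \(\kappa\) of the unit vector in the slot
\(x_\epsilon\) for kind (I), and in the slot \(y_\epsilon\) for kind (II). Put
\(\iota' = \iota + \kappa\pi\).

Fix \(\epsilon = (i,\beta)\), and let \(u \in U\) and \(s \in K\). Apply the identity
of \parref{blocks} at the point \(u + \iota w \in U\). It expresses
\[
F_j(u + s\eta_\epsilon + \iota' w) - F_j(u + \iota w)
\]
in terms of the monomials \(m_\alpha\). All of these vanish except for
\(m_\epsilon\), which equals \(s w^\beta\) for kind (I) and \(s^{q_i} w^\beta\) for
kind (II). So the difference is zero for \(j < i\), equals \(m_\epsilon\) for
\(j = i\), and is divisible by \(s w^\beta\) for \(j > i\).

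Taking \(s = 0\) shows that \(\iota'\) is admissible, and that \(\iota\) and
\(\iota'\) have the same Taylor coefficients on \(U\). Thus
\(\sh \cT_\epsilon(\iota') \geq \sh \cT_\epsilon(\iota)\) for every \(\epsilon\), and
maximality forces equality throughout. Next let \(s\) be arbitrary. Since weights
are nonnegative, only coefficients with index \(c \geq \epsilon\) depend on \(s\).
Moreover, \(\ell = \ell_\epsilon(\iota')\) satisfies \(\ell(\eta_\epsilon) = 1\).
Therefore the linear map
\[
\sigma \colon U \to V, \qquad u \mapsto u - \ell(u)\eta_\epsilon
\]
satisfies \(\sigma^*\ell = 0\) and
\(\sigma^* \cT_\epsilon(\iota') = \cT_\epsilon(\iota)|_U\).

Suppose that \(\ell\) lay in the algebra generated by a minimal tuple for
\(\cT_\epsilon(\iota')\). After a linear change, it would be an entry of that
tuple. Then \parref{shape-lemma}(iii) would give
\(\sh(\cT_\epsilon(\iota)|_U) < \sh \cT_\epsilon(\iota')\), although both sides
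equal \(\sh\cT_\epsilon(\iota)\). This proves Step 2.

\smallskip
\textbf{Step 3.} Work with \(\iota'\), and list \(\cS\) as
\(\epsilon_1 < \cdots < \epsilon_S\). Let \(B_{S+1}\) be generated by a minimal
tuple for the set of all \(\Theta'_c\). Using \parref{shape-lemma}(ii), choose in
descending order subalgebras \(B_k \subseteq B_{k+1}\) generated by minimal tuples
for \(\cT_{\epsilon_k}\). The linear form \(\ell_{\epsilon_k}\) lies in
\(B_{k+1}\), and by Step 2 it does not lie in \(B_k\).

Start with a system generating \(B_1\). Adjoin \(\ell_{\epsilon_1}\), extend to a
system generating \(B_2\), adjoin \(\ell_{\epsilon_2}\), and so on. The result is a
system \((h,\ell)\) generating \(B_{S+1}\). An unmarked \(\Theta_c\) preceded by
exactly \(k-1\) marked indices lies in \(B_k\), and those marked indices have
strictly smaller key. This gives (i) and (ii). Finally, the only \(\Theta'_c\) of
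degree at least \(d_r\) are the \(F_i\) with \(i < r\) and \(d_i = d_r\). So (iii)
follows from the minimality of the shape.
\end{proof}

\section{Curves}\label{section-curves}
Continue with a pure system \(F\) with \(d_r \geq 2\). This Section constructs curves
along which \(F_1,\ldots,F_{r-1}\) are constant and \(F_r\) is linear. The
parameters are of two sorts. The \(\mu_\gamma\) adjust the terms of low order in
\(t\). The \(\nu_\epsilon\) play the role of the \(u_k\) in \parref{qbic-curves}.

\para{Coordinates}\label{coordinates}
Set \(Q = \max_i q_i\), \(M = Q^2\), \(D = 2M\), and \(e = (Q+1)D + d_r\). With \(i\)
ranging over \(1,\ldots,r\), define
\begin{align*}
J & = \{(i,n) : 0 < n < D\}, \qquad J_0 = J \sqcup \{0\}, \\
\cE_1 & = \{(i,n) : D \leq n \leq (d_i - 1)e,\; q_i \mid n\}, \\
\cE_2 & = \{(i,n,\gamma) : D \leq n \leq (d_i - q_i)e,\; q_i \nmid n,\;
\gamma \in J_0\},
\end{align*}
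and \(\cE = \cE_1 \sqcup \cE_2\). An element of \(J\) or \(\cE\) has \emph{label}
\(i\) and \emph{key} \((n,i)\). Introduce parameters \(\mu_\gamma\) for
\(\gamma \in J\) and \(\nu_\epsilon\) for \(\epsilon \in \cE\), and put
\(\mu_0 = 1\). Let \(\theta \in K\) be a constant, to be chosen in
\parref{systems-parameterizable}. Let \(W\) have the following coordinates:
\[
\begin{array}{c|l|c|c}
\text{coordinate} & \text{range} & \text{weight} & \text{coefficient} \\ \hline
\xi_k & 0 \leq k \leq e & k & 1 \\
\zeta_{\gamma,k} & \gamma \in J_0,\; M \leq k \leq e & k & \mu_\gamma \\
\omega_\gamma & \gamma = (i,n) \in J & n & \mu_\gamma \\
\omega_* & & 0 & \theta \\
\upsilon_\epsilon & \epsilon \in \cE & Q & \nu_\epsilon
\end{array}
\]
Let \(g(t)\) be the curve in \(W\) along which each coordinate equals its
coefficient times \(t^{\text{weight}}\).

For \(d_i \geq 2\) and \((q,b) = (q_i,b_i)\), choose monomials of weight \(n\) of the
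forms
\begin{align*}
A_{i,n} & = (\xi_k \xi_{k'}^{b-1})^q
&& \text{for } 0 \leq n \leq (d_i - 1)e \text{ with } q \mid n, \\
B_{i,n,\gamma} & = \zeta_{\gamma,k}\, \xi_{k'}^{q(b-1)}
&& \text{for } M \leq n \leq (d_i - q)e \text{ and } \gamma \in J_0.
\end{align*}
These exist because \(e \geq M + d_r\), so that the ranges of weights obtained from
consecutive values of \(k'\) leave no gaps. For \(d_i = 1\), set \(A_{i,0} = 1\).
Thus \(A_{i,0} = \xi_0^{d_i-1}\) for all \(i\).

\para{The linear map}\label{linear-map}
Take a family of blocks \(\kappa\) over \(\{0\}\) indexed by
\(\cA = J \sqcup \cE \sqcup \{*\}\), where \(*\) has label \(r\). Choose a linear map
\(W \to K^{3\cA}\) under which the block monomials pull back to
\[
\begin{aligned}
m_* & = \omega_* A_{r,0}, &\qquad
m_\epsilon & = \upsilon_\epsilon A_{i,n-Q}
&& \text{for } \epsilon = (i,n) \in \cE_1, \\
m_\gamma & = \omega_\gamma A_{i,0} \;\text{ for } \gamma = (i,n) \in J, &\qquad
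m_\epsilon & = \upsilon_\epsilon^{q_i} B_{i,n-q_iQ,\gamma}
&& \text{for } \epsilon = (i,n,\gamma) \in \cE_2.
\end{aligned}
\]
These are defined because \(q_i \mid Q\) and \(D - Q^2 = M\). The monomial \(m_*\)
has weight \(0\), and each of the others has weight \(n\). Let \(\iota_0\) be the
composite of this map with \(\kappa\).

Mark the coefficients of the following monomials in \(F_i\): the \(A_{i,0}\) for
\(i < r\), the \(A_{i,n}\) for \((i,n) \in \cE_1\), and the \(B_{i,n,\gamma}\) for
\((i,n,\gamma) \in \cE_2\). Let \(\iota\) and \((h,\ell)\) be given by
\parref{independence}. Write the entries of \(\ell\) as \(\ell_i\) for \(i < r\) and
\(\ell_\epsilon\) for \(\epsilon \in \cE\). None of this depends on \(\theta\). By
construction,
\[
F_i(\iota w) = \sum\nolimits_{i(\alpha) = i} m_\alpha
+ P_i\big((m_\alpha)_{i(\alpha) < i}\big). \tag{\(\star\)}
\]

\begin{Lemma}\label{support}
Let \(w^\beta\) be a monomial of weight \(n \geq D\) occurring in
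\(F_i(v + \iota w)\). Then \(n \leq (d_i - 1)e\). If \(q_i \nmid n\), then
\(n \leq (d_i - q_i)e\).
\end{Lemma}

\begin{proof}
Write \((d,q,b) = (d_i,q_i,b_i)\). If \(d = 1\), then by \((\star)\) only weights
less than \(D\) occur. So assume \(d \geq 2\). When \(q > 1\), Euler's identity in
\parref{filtration} shows that, in any linear pullback of \(F_i\), every monomial
is one variable times a \(q\)-th power.

Suppose first that \(|\beta| < d\). Then \(n \leq (d-1)e\). If \(q \nmid n\), the
lone variable is a coordinate of \(w\), so the \(q\)-th power involves \(v\). Hence
\(n \leq e + q(b-1)e = (d-q)e\).

Suppose now that \(|\beta| = d\), so that \(w^\beta\) comes from a product of \(k\)
block monomials in \((\star)\). If \(k = 1\), then \(w^\beta = m_\alpha\) with
\(\alpha \in \cE\) of label \(j \leq i\) and \(d_j = d\). By \parref{pure}(ii),
\(q \mid q_j\), and both bounds follow from the definition of \(\cE\).

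If \(k > 1\), then \(k \geq q+1\). This is clear for \(q = 1\). For \(q > 1\), view the
product \(\prod m_\alpha^{k_\alpha}\) on \(K^{3\cA}\), where \(k_\alpha\) is the
exponent of \(x_\alpha\). The product is a variable times a \(q\)-th power, so the
\(k_\alpha\) are divisible by \(q\), except for one that is congruent to \(1\). Thus
\(k \equiv 1 \pmod q\), which gives the claim. Each \(m_\alpha\) has weight at most
\((\deg m_\alpha - 1)e + D\). Therefore
\(n \leq de - (q+1)(e-D) \leq (d-q)e\), since \((q+1)D \leq e\).
\end{proof}

\para{The equations}\label{equations}
Put \(f(t) = v + \iota g(t)\), and let \(L_{i,n} \in R[\mu,\nu]\) be the coefficient
of \(t^n\) in \(F_i(f(t))\). Decompose
\[
g(t) = g_\flat(t) + \sum\nolimits_{\gamma \in J_0} \mu_\gamma\, g_\gamma(t).
\]
Here \(g_\flat\) collects the coordinates \(\xi_0\), \(\omega_*\), and
\(\upsilon_\epsilon\), so it is a polynomial in \(t^Q\). The curve \(g_0\) collects
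the \(\xi_k\) with \(k \geq 1\) and the \(\zeta_{0,k}\). For \(\gamma \in J\), the
curve \(g_\gamma\) collects \(\omega_\gamma\) and the \(\zeta_{\gamma,k}\). The
\(g_\gamma\) do not involve the parameters.

Suppose \(q_i > 1\). The gradient \(\nabla F_i(f(t))\) consists of \(q_i\)-th powers.
Hence each coefficient of
\[
G_{i,\gamma}(t) = \iota g_\gamma(t) \cdot \nabla F_i(f(t))
\]
is a \(q_i\)-th power in \(R[\mu,\nu]\). Define \(E_\epsilon \in R[\mu,\nu]\) by
\[
E_\epsilon = L_{i,n} \;\text{ for } \epsilon = (i,n) \in \cE_1,
\qquad
E_\epsilon^{q_i} = [t^n]\, G_{i,\gamma}(t)
\;\text{ for } \epsilon = (i,n,\gamma) \in \cE_2.
\]
In Euler's identity \(F_i(f) = f \cdot \nabla F_i(f)\), the contribution of
\(v + \iota g_\flat\) is a polynomial in \(t^{q_i}\). So for \(q_i \nmid n\) and
\(D \leq n \leq (d_i - q_i)e\),
\[
L_{i,n} = \sum\nolimits_{\gamma \in J_0} \mu_\gamma\, E_{(i,n,\gamma)}^{q_i}.
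\]
Consider now the equations
\[
L_\gamma = \delta_{\gamma,(r,1)} \;\;(\gamma \in J),
\qquad
E_\epsilon = 0 \;\;(\epsilon \in \cE). \tag{\(\star\star\)}
\]
By the preceding identity and \parref{support}, they imply that
\[
F_i(f(t)) = L_{i,0} \;\;\text{for } i < r,
\qquad
F_r(f(t)) = L_{r,0} + t.
\]

\begin{Lemma}\label{triangular}
The \(L_\gamma\), the \(E_\epsilon\), and the \(L_{i,0}\) with \(i < r\) are
polynomials in \(h, \ell, \mu, \nu\). Furthermore:
\begin{enumerate}
\item \(L_{i,0} - \ell_i\) involves only \(h\) and \(\ell_1,\ldots,\ell_{i-1}\). Among
the entries of \(\ell\), the \(L_\gamma\) involve only \(\ell_1,\ldots,\ell_{r-1}\),
and \(E_\epsilon - \ell_\epsilon\) involves only those of smaller key.
\item After setting \((h,\ell) = 0\), the polynomials \(L_\gamma - \mu_\gamma\) and
\(E_\epsilon - \nu_\epsilon\) involve only parameters of smaller key.
\item If \((h,\ell)(v) = 0\), then \(L_{i,0} = 0\) for \(i < r\), and
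\(L_{r,0} = F_r(v) + \theta\).
\end{enumerate}
\end{Lemma}

\begin{proof}
A term \(\Theta_{i,\beta} w^\beta\) contributes to \(F_i(f(t))\) and to
\(G_{i,\gamma}(t)\) only in degree \(\wt w^\beta\). So by
\parref{independence}(ii), for (i) it suffices to examine the marked coefficients
whose key is exactly \((n,i)\). For \(0 < n < D\) there are none. For \(n = 0\) and
\(i < r\), or for \((i,n) \in \cE_1\), there is one. It belongs to \(A_{i,n}\), which
equals \(t^n\) along \(g\).

For \(\epsilon = (i,n,\gamma) \in \cE_2\), the marked monomials of key \((n,i)\) are
the \(B_{i,n,\gamma'}\). Their exponents in the \(\xi\) are divisible by \(p\), so
the derivative of \(B_{i,n,\gamma'}\) in the direction \(g_\gamma(t)\), evaluated at
\(g(t)\), is \(\delta_{\gamma,\gamma'} t^n\). Thus
\((E_\epsilon - \ell_\epsilon)^{q_i}\) is a polynomial in \(h\), \(\mu\), \(\nu\), and
the entries of \(\ell\) of smaller key. These are among the variables of the
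polynomial ring \(R[\mu,\nu]\), so the same is true of
\(E_\epsilon - \ell_\epsilon\). This proves (i).

Setting \((h,\ell) = 0\) annihilates \(\Theta_c\) for all \(c \in \cC\). This replaces
\(F_i(v + \iota w)\) by \(\delta_{i,r} F_r(v) + F_i(\iota w)\), which is described by
\((\star)\). Along \(g\), the block monomials are
\[
m_* = \theta, \qquad m_\gamma = \mu_\gamma t^n, \qquad
m_\epsilon = \nu_\epsilon t^n \;\;(\epsilon \in \cE_1), \qquad
m_\epsilon = \mu_\gamma \nu_\epsilon^{q_i} t^n \;\;(\epsilon \in \cE_2).
\]
This gives (iii). Moreover, the part of weight \(n > 0\) in \((\star)\) is the sum of
the \(m_\alpha\) of key \((n,i)\), plus a polynomial in block monomials of smaller
key. Every \(\mu_\gamma\) has smaller key than every \(\nu_\epsilon\), so (ii)
follows for \(J\) and \(\cE_1\). For \(\epsilon = (i,n,\gamma) \in \cE_2\), the
derivative of \(m_{(i,n,\gamma')}\) in the direction \(g_\gamma(t)\) is
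\(\delta_{\gamma,\gamma'} \nu_\epsilon^{q_i} t^n\). Taking \(q_i\)-th roots gives
(ii) in this case as well.
\end{proof}

Let \(\Aff^s\) be the affine space with coordinates \((h,\ell)\). By
\parref{triangular}, the equations \((\star\star)\) define a closed subscheme of
\(\Aff^s \times \Aff^J \times \Aff^\cE\). It is both rational and generically
\'etale over \(\Aff^s\), in the following precise sense:

\begin{Proposition}\label{base}
This subscheme has an open subset \(T\), containing a point \(o\) over
\(0 \in \Aff^s\), such that \(T \to \Aff^s\) is \'etale and the functions
\((L_{1,0},\ldots,L_{r-1,0},h,\nu)\) define an open immersion of \(T\) into affine
space.
\end{Proposition}

\begin{proof}
By \parref{triangular}(ii), the equations over \(0 \in \Aff^s\) are unitriangular in
\((\mu,\nu)\). So they have a unique solution \(o\), at which the Jacobian with
respect to \((\mu,\nu)\) is unitriangular. This gives \'etaleness near \(o\).

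It remains to solve for \(\ell\) and \(\mu\) in terms of the listed functions. First,
\parref{triangular}(i) determines \(\ell_1,\ldots,\ell_{r-1}\) successively. Next,
for \(\gamma = (i',n')\), the parameter \(\mu_\gamma\) multiplies only coordinates of
weight at least \(\min(n',M)\). So for \(0 < n < M\), the polynomials
\(L_{1,n},\ldots,L_{r,n}\) involve only the \(\mu_\gamma\) with \(n' \leq n\), and they
are affine-linear in those with \(n' = n\). Likewise, the \(L_{i,n}\) with
\(M \leq n < 2M = D\) are affine-linear in the \(\mu_\gamma\) with \(n' \geq M\). The
matrices of these successive linear systems are diagonal blocks of the Jacobian,
so they are invertible near \(o\). Hence the \(\mu_\gamma\) are determined as regular
functions. Finally, by \parref{triangular}(i), the equations \(E_\epsilon = 0\)
determine the \(\ell_\epsilon\) in order of increasing key.
\end{proof}

\section{Parameterization}\label{section-parameterization}
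Call a system \(F\) \emph{parameterizable} if \(F_\lambda\) is parameterizable, in
the sense of the Introduction, for almost all \(\lambda\).

\begin{Theorem}\label{systems-parameterizable}
Every system is parameterizable.
\end{Theorem}

\begin{proof}
Induct on the top degree and then on the number of entries of top degree. The
result is clear for systems of linear forms.

Suppose that a system \(F\) lies in \(K[F']\) for a parameterizable system \(F'\). By
\parref{systems}, \(F\) extends to a system \((F,F'')\) generating \(K[F']\). This
differs from \(F'\) by an automorphism of affine space fixing the origin, so it is
parameterizable. Regarding the values of \(F''\) as further parameters shows that
\(F\) is parameterizable. By \parref{purify}, it may therefore be assumed that \(F\)
is pure, with \(d_r \geq 2\).

Let \((h,\ell)\) be the system of \parref{linear-map}. By
\parref{independence}(iii) and induction, it is parameterizable. So for almost all
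\(\lambda\), there are an open subset
\(\Omega'_\lambda \subseteq \Aff^s \times \Aff^m\) and a smooth morphism
\(\Psi'_\lambda \colon \Omega'_\lambda \to V_\lambda\) over \(\Aff^s\), as well as a
point \(o'_\lambda \in \Omega'_\lambda\) over \(0\). The points
\(\Psi'_\lambda(o'_\lambda)\) define a vector \(v_0 \in V\). Choose
\(\theta = -F_r(v_0)\).

The conclusions of \parref{equations}, \parref{triangular}, and \parref{base}
amount to finitely many polynomial identities and inequations. They therefore hold
for almost all \(\lambda\). Fix such a \(\lambda\) and drop it from the notation. Put
\[
\Omega = T \times_{\Aff^s} \Omega'.
\]
This is open in \(T \times \Aff^m\). By \parref{base}, it is thus an open subset of
an affine space that has \(L_{1,0},\ldots,L_{r-1,0}\) among its coordinates. The map
\(v \colon \Omega \to \Omega' \to V\) is smooth, being \'etale followed by smooth.
Define
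\[
\Psi \colon \Omega \times \Aff^1 \to V,
\qquad \Psi = f(t) = v + \iota g(t).
\]
The vector \(g(0)\) does not depend on the parameters. So the restriction of
\(\Psi\) to \(t = 0\) is a translate of \(v\), and \(\Psi\) is smooth along
\(\Omega \times \{0\}\).

By \parref{equations},
\[
F \circ \Psi = (L_{1,0},\ldots,L_{r-1,0},\, L_{r,0} + t).
\]
Since \(L_{r,0}\) is a regular function on \(\Omega\), the coordinate \(t\) may be
replaced by \(L_{r,0} + t\). Then \(\Omega \times \Aff^1\) becomes an open subset of
an affine space on which \(F \circ \Psi\) is a coordinate projection. By
\parref{triangular}(iii) and the choice of \(\theta\), this projection vanishes at
the point \((o,o')\) with \(t = 0\). Restricting \(\Psi\) to its smooth locus
completes the induction.
\end{proof}

\para{Proofs of Theorems \ref{main} and \ref{strong}}\label{proof-main}
Suppose that Theorem \ref{strong} fails for some degrees. For each \(\lambda\),
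choose an algebraically closed field \(\kk_\lambda\) and a tuple \(F_\lambda\) over
it, of these degrees and of collective strength at least \(\lambda\), that is not
parameterizable. The limit is a system, and this contradicts
\parref{systems-parameterizable}.

Now let \(X \subset \PP^n\) be a smooth complete intersection with equations
\(F_1,\ldots,F_r\). Suppose that a nontrivial combination of equations of equal
degree is \(\sum_{s=1}^\sigma A_s B_s\). Then the Jacobian of \(F\) drops rank at
every point of \(X\) where all the \(A_s\) and \(B_s\) vanish. Such a point exists
unless \(2\sigma > n - r\). So the collective strength exceeds \((n-r)/2\), and
Theorem \ref{strong} applies once \(n\) is large.

Restricting \(\Psi\) to the fibre over \(0\) gives a smooth morphism from a nonempty
open subset of \(\Aff^m\) to the affine cone over \(X\). Since \(X\) is irreducible,
the induced rational map \(\Aff^m \dashrightarrow X\) is dominant and generically
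smooth. \qed

\para{Remarks}
First, smoothness enters \parref{proof-main} only through the bound on strength.
So Theorem \ref{main} holds equally for complete intersections whose singular
locus has large codimension compared to the degrees.

Second, two problems are left open. The passage to the limit gives no explicit
value of \(N\) in Theorem \ref{main}, and Theorem \ref{qbic} does not decide whether
the Fano \(q\)-bics with \(q + 1 \leq n \leq 2q + 1\) are separably unirational.

\begin{thebibliography}{HMP98}

\bibitem[AH20]{AH}
T.~Ananyan and M.~Hochster, \emph{Small subalgebras of polynomial rings and
Stillman's conjecture}, J. Amer. Math. Soc. \textbf{33} (2020), 291--309.

\bibitem[BDS24]{BDS}
A.~Bik, J.~Draisma, and A.~Snowden, \emph{Two improvements in Brauer's theorem on
forms}, arXiv:2401.02067.

\bibitem[BMR25]{BMR}
R.~Beheshti, S.~Mukhopadhyay, and E.~Riedl, \emph{Separable rational connectedness
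and \(k\)-plane sections of hypersurfaces}, arXiv:2512.15903.

\bibitem[BR21]{BR}
R.~Beheshti and E.~Riedl, \emph{Linear subspaces of hypersurfaces}, Duke Math. J.
\textbf{170} (2021), 2263--2288.

\bibitem[Che23]{Cheng:Forms}
R.~Cheng, \emph{\(q\)-bic forms}, arXiv:2301.09929.

\bibitem[Che24]{Cheng:Free}
R.~Cheng, \emph{Free curves in Fano hypersurfaces must have high degree},
arXiv:2404.17341.

\bibitem[Che25a]{Cheng:Profiles}
R.~Cheng, \emph{Profiles, linear spaces, and unirationality of complete
intersections}, arXiv:2508.08395.

\bibitem[Che25b]{Cheng:Tangent}
R.~Cheng, \emph{Unirationality of hypersurfaces via highly tangent lines},
arXiv:2511.07545.

\bibitem[CZ14]{CZ}
Q.~Chen and Y.~Zhu, \emph{Very free curves on Fano complete intersections},
Algebr. Geom. \textbf{1} (2014), 558--572.

\bibitem[ESS19]{ESS}
D.~Erman, S.~V. Sam, and A.~Snowden, \emph{Big polynomial rings and Stillman's
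conjecture}, Invent. Math. \textbf{218} (2019), 413--439.

\bibitem[HMP98]{HMP}
J.~Harris, B.~Mazur, and R.~Pandharipande, \emph{Hypersurfaces of low degree},
Duke Math. J. \textbf{95} (1998), 125--160.

\bibitem[LT26]{LT}
B.~Lehmann and S.~Tanimoto, \emph{Geometric Manin's conjecture in characteristic
\(p\)}, arXiv:2601.09227.

\bibitem[PS92]{PS}
K.~Paranjape and V.~Srinivas, \emph{Unirationality of the general complete
intersection of small multidegree}, Ast\'erisque \textbf{211} (1992), 241--248.

\bibitem[Shi74]{Shioda}
T.~Shioda, \emph{An example of unirational surfaces in characteristic \(p\)},
Math. Ann. \textbf{211} (1974), 233--236.

\bibitem[STZ18]{STZ}
J.~M. Starr, Z.~Tian, and R.~Zong, \emph{Weak approximation for Fano complete
intersections in positive characteristic}, arXiv:1811.02466.

\bibitem[WW26]{WW}
J.~Waldron and J.~Witaszek, \emph{An irregular smooth Fano fourfold in positive
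characteristic}, arXiv:2609.29924.

\bibitem[Zhu11]{Zhu}
Y.~Zhu, \emph{Fano hypersurfaces in positive characteristic}, preprint, 2011.

\end{thebibliography}
\end{document}
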